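\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbc}{\mathbb C}
\newcommand{\bbf}{\mathbb F}
\newcommand{\bbp}{\mathbb P}
\newcommand{\bbq}{\mathbb Q}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\cald}{\mathcal D}
\newcommand{\calz}{\mathcal Z}
\newcommand{\gM}{\mathfrak M}
\newcommand{\Mc}{\mathfrak M^c_{+,0}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title[Positive Sasakian Structures in Dimension Five]{Positive Sasakian Structures and Contact Topology in Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all closed simply connected $5$-manifolds on which the moduli space of positive Sasaki classes with vanishing first Chern class has infinitely many components. They are exactly the manifolds with infinitely many contact structures of this type. We also determine when the moduli space is empty, and classify the simply connected $5$-manifolds that admit a positive Sasakian structure. Finally we construct Sasaki-Einstein metrics in infinitely many contact structures on $k(S^2\times S^3)\#nM_2$ for all $k\geq2$ and $n\geq1$.
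\end{abstract}

\maketitle

\section{Introduction}
In dimension five, questions about Sasakian geometry can have complete answers. The simply connected manifolds were classified by Smale and Barden \cite{Sma,Bar}, and the quotient of a quasi-regular positive Sasakian structure is a log del Pezzo surface. Boyer, Macarini and van Koert \cite{BMvK} introduced the moduli space $\Mc(M)$ of positive Sasaki classes on $M$ whose contact bundle $\cald$ has $c_1(\cald)=0$. Using Brieskorn links, they proved that it has infinitely many components, with distinct contact structures, for the connected sums $k(S^2\times S^3)$ and for the five rational homology spheres $M_2,M_3,M_5,2M_3,4M_2$. For $S^5$ this goes back to Ustilovsky \cite{Ust}.

In this paper we decide, for every closed simply connected $5$-manifold, whether $\Mc(M)$ is empty, has finitely many components, or has infinitely many. We write $M_m$ for the simply connected spin $5$-manifold with $H_2=\bbz_m^2$, $M_\infty$ for $S^2\times S^3$, and $X_\infty$ for the nontrivial $S^3$-bundle over $S^2$. Multiples denote connected sums.

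\begin{theorem}\label{infinite}
A closed simply connected $5$-manifold $M$ satisfies $|\pi_0(\Mc(M))|=\aleph_0$ if and only if it is one of the following:
\begin{itemize}
\item[(a)] $kM_\infty\#M'$, where $k\geq0$ is arbitrary and $M'$ is one of
$$S^5,\quad nM_2\ (n\geq1),\quad M_3,\quad 2M_3,\quad M_4,\quad M_5;$$
\item[(b)] $M_6$ or $M_\infty\#M_6$.
\end{itemize}
Each of these carries infinitely many inequivalent contact structures of positive Sasaki type with $c_1(\cald)=0$. Every other $M$ carries only finitely many.
\end{theorem}

\begin{theorem}\label{finite}
For $M$ closed, simply connected and of dimension five, $\Mc(M)$ is nonempty with finitely many components if and only if $M$ is one of the following:
\begin{itemize}
\item[(c)] $kM_\infty\#M_m$ with $m\geq6$ and $0\leq k\leq8$, except for the two manifolds in {\rm(b)} and the rational homology spheres $M_m$ with $30\mid m$;
\item[(d)] $3M_3$, $4M_3$, $2M_4$, $2M_5$, $M_\infty\#3M_3$ or $M_\infty\#2M_4$.
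\end{itemize}
Moreover, $M$ admits a positive Sasakian structure, with no condition on $c_1(\cald)$, if and only if it occurs in {\rm(a)--(d)} or is obtained from such a manifold by replacing a summand $M_\infty$ with $X_\infty$.
\end{theorem}

These results build on work of Koll\'ar \cite{Kol05,Kol09}. He found the possible torsion subgroups of $H_2(M,\bbz)$, and classified the structures when the torsion is $\bbz_3^8$, $\bbz_4^4$, $\bbz_5^4$, or $\bbz_m^2$ with $m\geq12$. Infinite series of positive Sasaki-Seifert structures were known on $nM_2$ \cite[Theorem 10.2.9]{BG}. Boyer and Nakamaye \cite{BN} found such series on $M_4$, $M_6$, $M_\infty\#nM_2$ and finitely many further manifolds, without comparing the contact structures. What we add is the construction for all $k$, the distinction of the contact structures, and the sharp restrictions for torsion $\bbz_3^6$ and $\bbz_m^2$ with $6\leq m\leq11$. This solves Problem~1 of \cite{BN}, which is the simply connected five dimensional case of the first problem in \cite{Kol05}. It also answers the question in \cite{BN} of whether $M_7$ has finitely many families.

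We next turn to the moduli space $\gM^{SE}(M)$ of Sasaki-Einstein (SE) structures. For spheres, infinitely many families were found in \cite{CS,LST}.

\begin{theorem}\label{SE}
The manifolds $kM_\infty\#nM_2$ with $k\geq2$ and $n\geq1$, as well as $M_6$ and $M_\infty\#M_6$, carry SE structures in infinitely many inequivalent contact structures. In particular $\gM^{SE}$ has infinitely many components for each of them. If $M$ occurs in {\rm(b), (c)} or {\rm(d)}, every component of $\Mc(M)$ contains an SE structure.
\end{theorem}

SE metrics on $kM_\infty\#nM_2$ were known for $k\leq2$ \cite{Kol05,PW,JKPW} and in some cases with $n\leq2$ \cite{BN}. Their existence for $k\leq8$ is a conjecture recorded in \cite{JKPW}. We now have existence for all $k$ and $n$. We do not determine the values of $k$ for which $kM_\infty\#M'$ has an SE metric when $M'=M_3,2M_3,M_4,M_5$. These four series are the only simply connected cases in dimension five that remain open.

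Many of our examples are not presented as hypersurface links, and we do not know Liouville fillings for them. In Section \ref{mecsec} we therefore show that the mean Euler characteristic is a contact invariant without such a filling. Section \ref{exsec} contains the examples, Sections \ref{bddsec} and \ref{bettisec} the restrictions, and Section \ref{SEsec} the Einstein metrics.

\section{Sasakian Structures and Log del Pezzo Orbifolds}
We refer to \cite{BG} for Sasakian geometry, to \cite[Section 2]{BMvK} for the moduli spaces, and to \cite{KM} for lc, klt and plt pairs. The log discrepancy of a divisor or valuation $v$ with respect to a boundary $B$ is written $A_B(v)$. By Gray's theorem, the isomorphism class of $\cald$ is locally constant on $\Mc(M)$.

A small change of the Reeb field makes a Sasakian structure on a $5$-manifold $M$ quasi-regular. Then $M$ is the circle bundle of an ample orbifold line bundle $L$ over an orbifold $\calz=(S,\Delta)$, where $\Delta=\sum(1-\frac1{m_i})D_i$ and the curves $D_i$ are smooth. The structure is positive exactly when
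$$H:=-(K_S+\Delta)$$
is ample, and then $S$ is rational. If $M$ is also simply connected, Koll\'ar \cite[5.7, 6.3]{Kol05} proved that at most one $D_i$ is irrational and that
\begin{equation}\label{H2}
H_2(M,\bbz)=\bbz^{\rho(S)-1}\oplus\bbz_m^{2g}.
\end{equation}
Here $\rho$ is the Picard number, and $m,g$ are the multiplicity and genus of the irrational component $C$. There is no torsion if there is no such component. We put $b=1-\frac1m$ throughout. The condition $c_1(\cald)=0$ says that $H=IL$ for a positive integer $I$. In that case $M$ is spin, so \eqref{H2} determines it \cite{Sma}.

The group $\Pic(\calz)=H^2_{orb}(\calz,\bbz)$ is obtained from the class group $\Cl(S)$ by formally adjoining the classes $D_i/m_i$. We call a class \emph{faithful} if every local group acts faithfully on its fibre.

\begin{lemma}\label{realize}
Suppose that $H$ is ample and faithful, that $\pi_1^{orb}(\calz)$ is abelian, and that $\Pic(\calz)$ is torsion free. Write $H=IL$ with $I>0$ and $L$ primitive. Then the circle bundle of $L$ is a simply connected manifold with a positive Sasakian structure and $c_1(\cald)=0$.
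\end{lemma}

\begin{proof}
The class $L$ is faithful, so the total space is smooth. The finite group $H_1^{orb}(\calz)$ is dual to the torsion of $\Pic(\calz)$, so $\pi_1^{orb}(\calz)=1$. As $L$ is primitive, the map $\pi_2^{orb}(\calz)\to\pi_1(S^1)$ is onto.
\end{proof}

Two observations will be used to check the hypotheses. First, at a toric point of $(S,\Delta)$ let $u,u'\in\bbz^2$ be the primitive ray generators multiplied by the multiplicities of the corresponding curves. The local group is $\bbz^2/\langle u,u'\rangle$, and its element $\alpha u+\alpha'u'$ acts on the fibre of $H$ by $e^{2\pi i(\alpha+\alpha')}$. Hence
\begin{equation}\label{edge}
\text{$H$ is faithful at this point if and only if $u-u'$ is primitive.}
\end{equation}
Second, suppose that a smooth curve $C$ with $C^2>0$ on a smooth compactification of $\bbc^2$ meets the boundary transversally. Then $\pi_1(\bbc^2\setminus C)$ is abelian by Nori's theorem \cite[3.27]{Nor}. So $\pi_1^{orb}$ is abelian for every orbifold containing $\bbc^2\setminus C$ as a dense Zariski open set. All our examples contain such a set.

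\begin{lemma}\label{bounded}
For simply connected $M$, the set $\pi_0(\Mc(M))$ is countable. It is finite if there is $\epsilon>0$ such that $A_\Delta\geq\epsilon$ on all divisors over $S$, for all quotients $(S,\Delta)$ of quasi-regular structures in $\Mc(M)$.
\end{lemma}

\begin{proof}
Fix $\epsilon$. The surfaces $S$ with $A_\Delta\geq\epsilon$ and $H$ ample form a bounded family by Alexeev's theorem \cite{Ale}. We have $m_i\leq1/\epsilon$, and the degree of $\Delta$ is less than that of $-K_S$. After stratifying, the orbifolds $\calz$ are therefore fibres of finitely many smooth families of orbifolds with $H$ ample, over connected bases.

The class $L$ is determined as the primitive root of $H$. Along a path in a base we can choose K\"ahler forms representing $L$, and connections, smoothly. Ehresmann's theorem turns this into a path of Sasakian structures on $M$. Two structures with the same $\calz$ and $L$ are joined, up to diffeomorphism, by rescaling and linear interpolation. So each family meets only one component. Letting $\epsilon\to0$ gives countability.
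\end{proof}

\section{Contact Homology and the Mean Euler Characteristic}\label{mecsec}
Let $S_r\subset S$ be the set of points whose local group has order $r$, and put
$$e(\calz)=\sum_r r\,\chi(S_r),\qquad \bar\chi=\frac{e(\calz)}{2I}.$$
This is the mean Euler characteristic of \cite{KvK,BMvK}. Its invariance is proved there in the presence of a suitable Liouville filling.

\begin{proposition}\label{mec}
For quasi-regular positive Sasakian structures with $c_1(\cald)=0$ on simply connected $5$-manifolds, $\bar\chi$ depends only on the contact structure.
\end{proposition}

\begin{proof}
Normalize the Reeb flow of the contact form $\eta$ to have period $1$. Since $\det\cald$ is the pull-back of $IL$, it has a trivialization in which the linearized flow has determinant $e^{2\pi iIt}$. We use the Morse-Bott perturbation $(1+\epsilon f)\eta$ of \cite{Bou}, with $f$ a Morse function on $\calz$. Below any given action bound, and for small $\epsilon$, the closed orbits are nondegenerate and are the iterates of the fibres over the critical points.

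Consider such an orbit, of unperturbed period $T$. The unperturbed linearized flow is unitary, with rotation numbers satisfying $\theta_1+\theta_2=IT$. Let $M^T$ be the fixed set of the time $T$ flow, and $j$ the Morse index of $f$ on $M^T/S^1$. The degree of the orbit, which in dimension five is its Conley-Zehnder index, is
$$2(\lceil\theta_1\rceil+\lceil\theta_2\rceil-1)+j.$$
This is nonnegative and equals $2IT+O(1)$. The orbit is good exactly when the local group preserves the orientation of the negative eigenspace of the Hessian on $M^T/S^1$. So the signed number of good orbits of period $T$ is $\chi(M^T/S^1)$; see \cite{Hep}. The sum of these numbers over $T\in(0,1]$ is $e(\calz)$.

Orbits of large action have large degree, uniformly for small perturbations. To see this, fix $T_0$ so that the Maslov quasimorphism of every unperturbed trajectory of length $T_0$ exceeds its defect by $2$. After any sufficiently small perturbation it still exceeds the defect by $1$. Thus the degree grows at least linearly with the period.

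It follows that there is a constant $c$ with the following property. For every $D$ there is a nondegenerate contact form for $\cald$, with no orbits of negative degree, whose numbers $n_d$ of good orbits of degree $d$ satisfy
\begin{equation}\label{count}
n_d\leq c\quad(d\leq D),\qquad \Big|\sum_{d\leq D}(-1)^dn_d-\bar\chi D\Big|\leq c.
\end{equation}

Now take two Sasakian structures with isomorphic contact structures. Passing to the conjugate structure if necessary, we may assume that the coorientations agree. Choose forms as in \eqref{count} for both. By Pardon \cite{Par}, there is a morphism $\mathcal A\to\mathcal A'$ of their contact differential graded algebras which induces an isomorphism in homology. Both algebras are free graded commutative on the good orbits.

A Sasakian manifold is strongly fillable \cite{NP}, and a strongly fillable contact manifold has nonzero contact homology \cite{MZ}. So $H_0(\mathcal A')$ is a nonzero finitely generated commutative $\bbq$-algebra. It has a homomorphism to $\bbc$, which gives compatible graded augmentations of $\mathcal A'\otimes\bbc$ and $\mathcal A\otimes\bbc$. These algebras are cofibrant, being free and nonnegatively graded. Hence the quasi-isomorphism induces an isomorphism of their linearized homologies.

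The Euler characteristic of the linearized homology in degrees $\leq D$ differs from $\sum_{d\leq D}(-1)^dn_d$ by at most $n_D$. Thus $|\bar\chi-\bar\chi'|D$ is bounded independently of $D$, and $\bar\chi=\bar\chi'$.
\end{proof}

\section{Families of Positive Sasakian Structures}\label{exsec}

\subsection{The manifolds in (a), and $M_6$}\label{mainfam}
Let $\beta\geq1$ be odd. In $Y=\bbp(\beta,2,1)$, with coordinates $x,y,z$, put
$$E=\{z=0\},\qquad C=\{x^2+y^\beta=z^{2\beta}\}.$$
The curve $C$ is smooth of genus $(\beta-1)/2$ and meets $E$ transversally at one smooth point. The curve $E$ passes through points of orders $2$ and $\beta$, and $E^2=1/(2\beta)$. Fix $m\geq2$ and $k\geq0$, and put
$$\kappa=\beta+2-2\beta b=2\beta\big(\tfrac12+\tfrac1\beta+\tfrac1m-1\big).$$
We assume that $\kappa>0$, or that $\kappa=k=0$. Choose a large integer $p$ such that
\begin{equation}\label{cong}
\gcd(p,m-1)=\gcd\big(r,m(\beta+2)\big)=1,\qquad\text{where } r=2\beta(p+k)-1.
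\end{equation}
There are infinitely many such $p$. Indeed, each relevant odd prime excludes at most two residues, and the prime $2$ at most one.

Let $W\to Y$ be the weighted blow-up of $C\cap E$ whose exceptional curve $Z$ has $\ord_ZE=p$ and $\ord_ZC=1$, together with the ordinary blow-ups of $k$ other smooth points of $E$. Call their exceptional curves $E_1,\dots,E_k$. On $W$ the curves $C$ and $E$ are disjoint, and
$$E^2=-\frac r{2\beta},\qquad E\cdot Z=1,\qquad Z^2=-\frac1p,\qquad (K_W+E)\cdot E=-\frac12-\frac1\beta.$$
So $E$ contracts to a cyclic quotient singularity of order $r$ on a surface $S$, with log discrepancy $a=(\beta+2)/r$. We take $\calz=(S,bC)$ and verify the hypotheses of Lemma \ref{realize}.

The pull-back of $H$ to $W$ is
$$\kappa\Big(E+pZ+\sum E_i\Big)+aE+bZ.$$
Its support is the whole complement of $\bbc^2$, so it is positive on every curve outside the support. Its degree is $0$ on $E$, $a$ on $E_i$, and $a-b/p$ on $Z$. The last number is positive when $\kappa p>b(2\beta k-1)$, which holds for large $p$. Thus $H$ is ample.

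At the point of order $r$ the class $H$ is faithful, because the fraction $a$ is in lowest terms. At $C\cap Z$ the vectors in \eqref{edge} are $(p,1)$ and $(0,m)$. So the local group has order $mp$, and $H$ is faithful by \eqref{cong}. At the other points of $C$ faithfulness is automatic. Finally, $\Cl(S)$ has the basis $Z,E_1,\dots,E_k$, and
$$C\sim(2\beta p-1)Z+2\beta\sum E_i.$$
The coefficients add up to $r$, which is prime to $m$. So $\Pic(\calz)$ is torsion free.

By \eqref{H2} we obtain a structure on $kM_\infty\#\frac{\beta-1}2M_m$. From $\chi(S)=k+3$ and $\chi(C)=3-\beta$ we get
$$e(\calz)=(m+2\beta)p+(2\beta+1)k-(m-1)(\beta-2).$$
If $k\geq1$, then $L\cdot E_1\in\frac1r\bbz$, so $I$ divides $\beta+2$ and $\bar\chi\to\infty$ with $p$. If $k=0$, then $L=Z/m$ and
$$\bar\chi=\frac{(m+2\beta)p-(m-1)(\beta-2)}{2(m\kappa p+m-1)},$$
which is strictly increasing in $p$ for $\beta\geq3$.

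The pairs $(\beta,m)=(2n+1,2)$ with $n\geq0$, and $(3,3)$, $(5,3)$, $(3,4)$, $(3,5)$, have $\kappa>0$. The pair $(3,6)$ has $\kappa=0$. Proposition \ref{mec} now gives infinitely many contact structures on $M_6$ and on every manifold in (a) other than $S^5$. For $S^5$ see \cite{Ust,BMvK}.

\subsection{The manifold $M_\infty\#M_6$}\label{m6fam}
Keep $Y,C,E$ as above with $\beta=3$, so that $K_Y+\frac56C+E\equiv0$. Let $p>1$ be prime to $5$ and put $N=6p-4$. Let $S\to Y$ be the weighted blow-up of $C\cap E$ with $\ord_ZE=p$ and $\ord_ZC=5$, and put $\Delta=\frac56C+(1-\frac1N)E$. Then
$$H=\frac EN+\frac Z6,\qquad H\cdot E=\frac1{30N},\qquad H\cdot Z=\frac2{15pN},$$
so $H$ is ample.

At the three special points of $E$, the vectors in \eqref{edge} are $(N,0)$ and one of $(p,5)$, $(1,3)$, $(-1,2)$. At $C\cap Z$ they are $(p,5)$ and $(0,6)$. All four differences are primitive. The group $\Cl(S)$ has the basis $E,Z$, and $C\sim6E+(6p-5)Z$. Hence $\Pic(\calz)$ is torsion free. The coefficient of $E/N$ in each of its classes is an integer, so $I=1$.

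We obtain a structure on $M_\infty\#M_6$. The curves $E$ and $C$ contribute $9N$ and $6p-6$ to $e(\calz)$, and their complement contributes $2$. So $\bar\chi=5N$, and again there are infinitely many contact structures.

\subsection{The manifolds in (c) and (d)}\label{known}
We recall known examples \cite{Kol05,Kol09,BG,BN}. A smooth del Pezzo surface obtained by blowing up $k$ points of $\bbp^2$, with a smooth anticanonical curve $C$, gives $kM_\infty\#M_m$ for $1\leq k\leq8$. Here $H=C/m$. The links of
$$x^2+y^4+z^4+w^m,\qquad x^3+y^3+z^3+w^m,\qquad x^2+y^3+z^6+zw^m$$
give $M_m$ when $m$ is prime to $2$, $3$, $5$, respectively. The Brieskorn links with exponents $(3,4,4,4)$, $(2,3,10,10)$ and $(2,5,6,6)$ give $3M_3$, $4M_3$ and $2M_5$. The link of $x^2y+y^5+z^5+w^4$ gives $2M_4$.

We write $\sigma$ and $F$ for the minimal section and a fibre of a Hirzebruch surface $\bbf_\ell$. For $(m,g)=(3,3)$ or $(4,2)$, take a smooth $C\in|2\sigma+(2g+2)F|$ on $\bbf_{g+1}$. Blow up the two points of $C$ on a general fibre, with exceptional curves $E_1,E_2$. Contract that fibre and $\sigma$ to a point of type $\frac1{2g+1}(1,2)$. Then $\Cl(S)$ has the basis $F,E_1$, with $C\sim(2g+1)F$ and $H=F/m$. Lemma \ref{realize} gives $M_\infty\#3M_3$ and $M_\infty\#2M_4$.

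\subsection{Manifolds that are not spin}\label{nonspin}
Every manifold in (a)--(d) with $b_2\geq1$ arises from an orbifold $(S,bC)$ of Section \ref{mainfam} or \ref{known}. In each case $\Pic(\calz)\otimes\bbz_2$ has the basis $C/m,E_1,\dots,E_k$, where $k=b_2$ and the $E_i$ are exceptional curves of ordinary blow-ups. The coefficient of $C/m$ in $H$ is nonzero modulo $2$. This is clear in Section \ref{known}. In Section \ref{mainfam} the coefficient is $m(p+1)+1$, which is odd by \eqref{cong}. Also, some odd multiple $rE_1$ is Cartier.

For a sufficiently ample Cartier divisor $D$, the class $H+rE_1+2D$ is ample and faithful. Its primitive root $L'$ is congruent to $H+E_1$ modulo $2$. As in Lemma \ref{realize}, the circle bundle of $L'$ is a simply connected positive Sasakian manifold, with homology \eqref{H2}. Its class $w_2$ is the image of $H$ in $(\Pic(\calz)/\bbz L')\otimes\bbz_2$, which is nonzero. By Barden's classification \cite{Bar}, a simply connected $5$-manifold whose $w_2$ is nonzero and has an integral lift is determined by $H_2$. So we have replaced one summand $M_\infty$ with $X_\infty$.

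\section{Irrational Branch Curves and Boundedness}\label{bddsec}
In this section and the next, $(S,\Delta)$ is a klt pair with $H$ ample and $\Delta=bC+\Delta'$. Here $C$ is smooth of genus $g\geq1$, and the coefficients of $\Delta'$ have the form $1-\frac1{m_i}$. Put
$$\lambda_1=\tfrac16,\qquad\lambda_2=\tfrac3{10},\qquad\lambda_g=\tfrac5{14}\quad(g\geq3).$$
On a smooth rational surface containing $C$, the residue sequence gives $h^0(K+C)=g$. The next proof extracts a divisor, runs a minimal model program and applies adjunction. This method comes from Shokurov's work on complements \cite{Sho}.

\begin{lemma}\label{key}
Let $B\geq0$ be a $\bbq$-divisor with $K_S+B\equiv0$ and $(S,B)$ lc, in which $C$ has coefficient $1-\lambda<1$. Suppose that $A_B(E)=0$ for a divisor $E$ over $S$. Then $\lambda\geq\lambda_g$.

Let $W\to S$ extract only $E$, with $W=S$ if $E\subset S$. If $\lambda<\frac14$, there is a birational morphism $W\to\bbp(3,2,1)$ taking $E$ to $\{z=0\}$ and $C$ to a smooth anticanonical curve in the smooth locus.
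\end{lemma}

\begin{proof}
We may assume $\lambda<\frac5{14}$. The surface $W$ is of Fano type, so we can run a minimal model program for $-E$. It contracts only rational curves that have positive intersection with $E$. So neither $E$ nor $C$ is contracted. It ends with a Mori fibre space $Y$ on which $E$ is relatively ample. If the base were a curve, a general fibre $F$ would give $2=B_Y\cdot F\geq2(1-\lambda)+1$, which is false. So $Y$ is klt with $\rho(Y)=1$.

The pair $(Y,E+(1-\lambda)C)$ is lc, and $(K_Y+E+(1-\lambda)C)\cdot E\leq0$. By adjunction $E\cong\bbp^1$, and the different has degree at most $2$. If $(Y,E)$ is not plt at $x\in E$, the different has coefficient $1$ there and $x\notin C$. Otherwise $x$ is a cyclic quotient point of some order $r_x\geq1$, and $(C\cdot E)_x=c_x/r_x$ for an integer $c_x$. The coefficient is then
$$1-\frac1{r_x}+(1-\lambda)\frac{c_x}{r_x}\leq1,$$
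so $c_x\leq1$. All nonzero coefficients are at least $\frac12$, and those at points of $C$ exceed $\frac12$.

Put $\delta=E^2>0$ and $\nu=(K_Y+E+C)\cdot E$. Since $h^0(K_Y+C)\geq g$, we have $\nu\geq\delta>0$. This forces at least three nonzero coefficients. By the bound on the degree there are exactly three, all at plt points. Summing over them gives
\begin{equation}\label{nu}
0<\nu=1-\sum_{x\notin C}\frac1{r_x}\leq\lambda\sum_{x\in C}\frac1{r_x}.
\end{equation}

A member of $|K_Y+C|$ has the form $(j-1)E+D$ with $j\geq1$ and $E\not\subset D$. Then $0\leq D\cdot E=\nu-j\delta<1$. In particular $D$ cannot pass through a smooth point of $Y$ on $E$. So each $j$ contributes at most one dimension to $H^0(K_Y+C)$, and $g\leq\nu/\delta$. Also $\delta$ is a multiple of $1/\mathrm{lcm}(r_x)$. The table lists all solutions of \eqref{nu} with $\lambda<\frac5{14}$, together with the resulting bounds.
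$$
\begin{array}{c|cccccccccc}
r_x,\ x\in C&1&1&1,1&1&1&1&2&1,1&1,2&1,1,1\\
r_x,\ x\notin C&2,3&2,4&2&2,5&2,6&3,3&2,3&3&2&-\\ \hline
\lambda\geq&1/6&1/4&1/4&3/10&1/3&1/3&1/3&1/3&1/3&1/3\\
g\leq&1&1&1&2&2&1&1&2&1&1
\end{array}
$$
Only the fourth column needs a further argument. There $g=3$ would require $\delta=\frac1{10}$ and a divisor $D$ with $D\cdot E=\frac1{10}$. But every nonzero local intersection number with $E$ is at least $\frac15$. The first assertion follows.

If $\lambda<\frac14$ we are in the first column. Then $\delta=\nu=\frac16$ and $K_Y+C\sim0$. The singular points on $E$ are therefore of types $A_1$ and $A_2$, and $E$ is a $(-1)$-curve on the minimal resolution. With its two neighbours it forms a fibre of a ruling, and the remaining $(-2)$-curve is a section.

In any other fibre, a component missing this section is contracted in $Y$, because $E$ is ample. So it is not a $(-1)$-curve. A reducible fibre cannot have a component of multiplicity one as its only $(-1)$-curve. Hence the other fibres are irreducible, which identifies $Y$ with $\bbp(3,2,1)$. The curve $C$ is smooth since its arithmetic genus is one.
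\end{proof}

Let $\pi:\tilde S\to S$ be the minimal resolution. We also write $H$ for $\pi^*H$, so that
$$H=-(K_{\tilde S}+bC+\Gamma),\qquad\Gamma=\sum\gamma_ZZ\geq0.$$
We say that a curve \emph{survives} if $\pi$ does not contract it, or equivalently if $H$ is positive on it. Every $(-1)$-curve survives. A surviving curve has $\gamma_Z=0$ or $\gamma_Z\geq\frac12$. For a smooth rational curve with $Z^2=-n$, adjunction gives
\begin{equation}\label{adj}
0\leq H\cdot Z\leq2-n(1-\gamma_Z)-b\,C\cdot Z.
\end{equation}
Likewise $0<H\cdot C\leq\frac1mC^2-(2g-2)$, so $C^2>0$ on $\tilde S$.

From now on we fix a klt boundary $B=\Delta+H'$, where $H'\equiv H$ is effective and does not contain $C$. Since $H$ is ample, we can require $\pi^*H'$ to contain the components of $\Delta'$ and the finitely many negative curves of $\tilde S$. For all these curves we then have the strict inequality $A_B<A_\Delta$.

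Choose a $2$-form whose only pole on $\tilde S$ is a simple pole along $C$. On any birational model write its divisor as $G-C$. Then $G\geq0$. For $1\leq t<m$ put
$$B_t=tB+(1-t)(C-G)=(1-\tfrac tm)C+t(\Delta'+H')+(t-1)G.$$
This divisor is effective and $K_S+B_t\equiv0$. For a divisor $Z\neq C$ over $S$ we have $A_{B_t}(Z)=tA_B(Z)-(t-1)(1+\ord_ZG)$, where $\ord_ZG$ is the vanishing order of the form. Thus
\begin{equation}\label{lower}
(S,B_t)\text{ is lc}\quad\Longrightarrow\quad A_\Delta(Z)\geq A_B(Z)\geq(1-\tfrac1t)(1+\ord_ZG).
\end{equation}

\begin{proposition}\label{eps}
If $m\lambda_g>1$, then $A_\Delta(Z)\geq1-1/(m\lambda_g)$ for all divisors $Z\neq C$ over $S$.
\end{proposition}

\begin{proof}
Suppose that $(S,B_{m\lambda_g})$ is not lc. Then $(S,B_t)$ is lc but not klt for some $1<t<m\lambda_g$. This contradicts Lemma \ref{key} with $\lambda=t/m$. Now apply \eqref{lower}.
\end{proof}

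\section{Bounds on the Second Betti Number}\label{bettisec}

\subsection{Genus one}
Here $g=1$ and $m=6$. There are two cases, according to whether $(S,B_{3/2})$ is lc.

\begin{lemma}\label{caselc}
If $(S,B_{3/2})$ is lc, then $A_\Delta(Z)\geq\frac13$ for all $Z\neq C$, and $\rho(S)\leq9$.
\end{lemma}

\begin{proof}
The first claim is \eqref{lower}. Starting from $\tilde S$, contract $(-1)$-curves disjoint from $C$ as long as possible, reaching a surface $S'$. The effective divisor $K_{S'}+C$ is then nef, and it has degree zero on $C$. By the Hodge index theorem it is trivial. So $d=C^2=10-\rho(S')$ lies between $1$ and $9$, and $G=K_{\tilde S/S'}$ on $\tilde S$.

For the components of $G$ and $\Gamma$, \eqref{lower} gives $1-\gamma_Z>\frac13(1+\ord_ZG)$. Hence all $\gamma_Z<\frac23$, and $G$ is reduced. This means that $G$ is a sum of disjoint $(-1)$-curves $G_1,\dots,G_s$. They have $\gamma_{G_i}<\frac13$, so $\gamma_{G_i}=0$. Since $H\equiv\frac16C-G-\Gamma$ is nef with $H^2>0$,
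$$0<1-\Gamma\cdot G_i=H\cdot G_i<\tfrac16H\cdot C\leq\tfrac d{36}\leq\tfrac14.$$
Thus $\frac34<\Gamma\cdot G_i<1$. As all coefficients are less than $\frac23$, the curve $G_i$ must meet a curve $Z$ with $0<\gamma_Z<\frac12$.

Such a $Z$ is contracted by $\pi$. If $Z^2=-n$, then \eqref{adj} gives $n+C\cdot Z\leq3$. So $G\cdot Z=n-2+C\cdot Z\leq1$, and $Z$ meets no other $G_j$. Therefore $\pi$ contracts at least $s$ curves, and $\rho(S)\leq\rho(S')\leq9$.
\end{proof}

\begin{lemma}\label{casenlc}
If $(S,B_{3/2})$ is not lc, then $\rho(S)\leq2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{key} to $B_t$ at the threshold $t\in(1,\frac32)$. We obtain $E$ and a morphism $W\to Y=\bbp(3,2,1)$. On $Y$ we have $G=0$. So $a=A_B(E)=1-\frac1t<\frac13$, and
$$B_Y=\tfrac56C+(1-a)E+a\Omega,$$
where $\Omega\equiv E$ is effective and contains neither $C$ nor $E$. Write $A^+$ for the log discrepancy of $(Y,\frac56C+E)$. The different of this pair on $E$ has coefficients $1-1/n_x$. Here $n_x=6$ at $C\cap E$, $n_x=3$ and $2$ at the singular points, and $n_x=1$ elsewhere.

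\smallskip
\emph{Step 1: $W\to Y$ is locally toric.}
Through a point $y\notin E$ there is an irreducible curve of class $2E$ which is smooth at $y$. Intersecting the other components of $\Omega$ with it shows that $\mult_y\Omega\leq\frac12$. So $\mult_yB_Y<1$, and $W\to Y$ is an isomorphism over $Y\setminus E$. The same bound shows that every component of $\Delta'$ other than $E$ is contracted in $Y$.

Let $Z\subset W$ be contracted to $x\in E$. Put $v=m_Z\ord_Z$, where $m_Z\geq1$ is its multiplicity in $\Delta$, so that $A_\Delta(v)=1$. Since $\Omega\cdot E=\frac16$, inversion of adjunction shows that $(Y,\frac56C+E+\frac6{n_x}\Omega)$ is lc near $x$. Hence
$$1\geq A_B(v)=A^+(v)+av(E)-av(\Omega)\geq\big(1-\tfrac{an_x}6\big)A^+(v)+av(E).$$
If $x$ is smooth, then $v(E)\geq1$, so $A^+(v)\leq1$. If $x$ is singular, then $A^+(v)<\frac65$ and $n_xA^+(v)\in\bbz$, so again $A^+(v)\leq1$.

The pair $(Y,\frac56C+E)$ is plt and analytically toric at $x$. A divisor over $x$ that is not toric is centred, on some smooth toric model, at a non-invariant point of an exceptional curve. It therefore has $A^+>1$. So $Z$ is toric.

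\smallskip
\emph{Step 2: ampleness as a convexity condition.}
Over $x$ choose lattice coordinates in which $E$ is the ray $(1,0)$, and the other invariant curve, with its multiplicity, gives the vector
$$u_\infty=(0,6),\ (1,3),\ (-1,2),\ (0,1)\qquad\text{for } n_x=6,\ 3,\ 2,\ 1.$$
Then $A^+(p,q)=q/n_x$. Put $N=1/A_\Delta(E)$ and $u_0=(N,0)$. Let $u_j=(p_j,q_j)$, for $1\leq j\leq s$, be the lattice vectors $m_Z\ord_Z$ of the curves over $x$, in order. We call them \emph{vertices}, and put $u_{s+1}=u_\infty$. By Step 1, $q_j\leq n_x$. As $H$ is positive on these curves, the polygon $0,u_0,\dots,u_{s+1}$ is convex, with a corner at every vertex.

Let the line $u_0u_1$ meet the level $q=n_x$ at $u_\infty+(w_x,0)$. Then $w_x\geq0$, with equality exactly when $s=0$. On $W$ we have $E^2=-\sum_xp_1/q_1$, and the different on $E$ has coefficients $1-1/q_1$. So
\begin{equation}\label{slack}
0\leq N\,H\cdot E=\sum_x\Big(\frac{N-p_1}{q_1}-\frac N{n_x}\Big)=\frac16-\sum_x\frac{w_x}{n_x}.
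\end{equation}
If this inequality is strict, then $E\subset S$, $N$ is an integer, and $\rho(S)$ is one more than the total number of vertices. Otherwise $\rho(S)$ equals that number.

A vertex of height $n_x$ gives $w_x\geq1$. By \eqref{slack} it must then be $(1,6)$ and be the only vertex, and we are done. So assume that all vertices have $q_j<n_x$. They lie over the three special points, which we label by $n_x$. Now \eqref{slack} reads
\begin{equation}\label{www}
w_6+2w_3+3w_2\leq1.
\end{equation}
The affine shears $(p,q)\mapsto(p+6(n_x-q)/n_x,q)$ preserve the lattices, the convexity of the broken lines and the numbers $w_x$. They replace $N$ by $N+6$. For the count we may thus assume $0\leq N<6$.

\smallskip
\emph{Step 3: counting vertices.}
The line through consecutive vertices $u_j,u_{j+1}$ meets the top level at $u_\infty+(w',0)$. Here $0<w'<w_x\leq1$, $(q_{j+1}-q_j)w'\in\bbz$, and $w'$ decreases strictly with $j$. Thus consecutive heights differ by at least $2$, and there is at most one vertex over each singular point. Three vertices over $C\cap E$ would have heights $1,3,5$ and give $w'=\frac12$ twice. So there are at most two.

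A vertex over a singular point contributes to \eqref{www} a positive number of one of the forms
\begin{equation}\label{cost}
\begin{aligned}
3w_2&=3(N_0-N), & N_0&\in1+2\bbz,\\
2w_3&=N_0-N, & N_0&\in1+3\bbz &&(\text{height }2),\\
2w_3&=4(N_0-N), & N_0&\in1+\tfrac32\bbz &&(\text{height }1).
\end{aligned}
\end{equation}
Let $\phi(N)$ be the least positive number of these forms. For integral $N$ we have $\phi(N)\geq1$. A first vertex $(p,q)$ over $C\cap E$ satisfies $6p=(6-q)N+qw_6$. This gives $1\leq p\leq6-q$ and $N\geq1$.

Suppose first that there is at most one vertex over $C\cap E$. If \eqref{www} is strict, then $N$ is integral and there are no other vertices. If equality holds, we must exclude a vertex over each of the three points. In that case $N\geq1$ and $3w_2\leq1$ give $N\in[\frac83,3)\cup[\frac{14}3,5)$. Then \eqref{cost} gives $2w_3>1$, a contradiction. So $\rho(S)\leq2$.

Suppose now that there are two vertices over $C\cap E$. Then $q_1\leq3$, and $u_2$ is an interior lattice point of the triangle $u_1,(0,6),(1,6)$. There is no such point if $p_1=1$ or $p_1=6-q_1$. The remaining cases are as follows, the bound on $w_6$ being the least possible $w'$.
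$$
\begin{array}{c|c|c|c|c}
u_1&u_2&w_6>&N\in&\phi(N)>\\ \hline
(2,3)&(1,5)&1/2&[3,\,7/2)&1/2\\
(2,2)&(1,5)&2/3&[5/2,\,8/3)&1\\
(3,2)&(1,5)&1/3&[4,\,13/3)&2\\
(2,1)&(1,4),\ (1,5)&1/3&[11/5,\,7/3)&2/3\\
(3,1)&(2,3),\ (1,5)&1/2&[17/5,\,7/2)&1/2\\
(4,1)&(2,4),\ (1,5)&1/4&[23/5,\,19/4)&3/4
\end{array}
$$
In each row $w_6+\phi(N)>1$, so there are no further vertices. Also $N$ can be integral only when $w_6=1$, so \eqref{www} is not strict. Hence $\rho(S)=2$.
\end{proof}

If $g=1$ and $m>6$, lowering the coefficient of $C$ to $\frac56$ keeps $H$ ample, because $C$ is nef. The two lemmas therefore give
\begin{equation}\label{nine}
\rho(S)\leq9\qquad\text{whenever $g=1$ and $m\geq6$.}
\end{equation}

\subsection{Higher genus}
Apart from the case $(m,g)=(3,3)$, the next result is due to Koll\'ar \cite{Kol05,Kol09}. We follow his plan of recovering $\tilde S$ from a ruled model.

\begin{proposition}\label{higher}
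Let $g\geq2$, $m\geq3$ and $(m,g)\neq(3,2)$. Then either $(m,g)\in\{(3,3),(4,2)\}$ and $\rho(S)\leq2$, or $(m,g)\in\{(3,4),(5,2)\}$ and $\rho(S)=1$.
\end{proposition}

\begin{proof}
If $\tilde S=\bbp^2$, then $C$ is a quartic and $m=3$. Otherwise choose a ruling of $\tilde S$. From $b\,C\cdot F<2$ we get $C\cdot F=2$. Every reducible fibre then contains a $(-1)$-curve of degree at most $1$ on $C$. So we can contract $\tilde S$ to some $\bbf_\ell$ keeping $C$ smooth. Choose $\ell$ maximal. No point of $C\cap\sigma$ is blown up, since an elementary transformation there would increase $\ell$.

On $\bbf_\ell$ we have $C\cdot\sigma=g+1-\ell\geq0$. The image of $B$ is $bC+\frac1m\Theta$, where
$$\Theta\equiv2\sigma+cF,\qquad c=\ell+2-(m-1)(g-1).$$
As $\Theta$ is big, $c\geq1$. The solutions $(m,g,\ell)$ are $(3,3,3)$, $(4,2,2)$, $(3,4,5)$, $(5,2,3)$ with $c=1$, and $(3,3,4)$, $(4,2,3)$ with $c=2$. In all cases $\gamma_\sigma<2/m$, and \eqref{adj} shows that $\sigma$ does not survive.

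Write $\Theta=(2-\alpha)\sigma+\sum c_iF_i+\Omega$, where $\Omega$ contains neither $\sigma$ nor a fibre. Then $\Omega\cdot F=\alpha$, and $\Omega\cdot\sigma\geq0$ gives $\sum c_i\leq c-\ell\alpha$. By the choice of $B$, its image has multiplicity greater than $1$ at every point that is blown up. A fibre containing such a point thus has $c_i+\alpha>1$. There are at most $c-1$ such fibres. If there are none, $\rho(S)=1$. So assume that $c=2$ and that there is one, $F_0$. Then $\rho(S)$ is the number of surviving curves over $F_0$.

By inversion of adjunction along $F_0$, a valuation $v$ centred on $F_0$ satisfies $v(\Omega)\leq\alpha(A_0(v)-v(F_0))$, where $A_0$ is the log discrepancy on $\bbf_\ell$ with no boundary. If $A_0(v)\leq3v(F_0)$, it follows that $v(\Theta)\leq v(2\sigma+2F_0)$. The coefficient of such a divisor in the crepant pull-back of $B$ is then at most its coefficient in that of
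$$B^+=bC+\tfrac2m(\sigma+F_0).$$
For $m=3$, the successive blow-ups with positive coefficient in $B^+$ are the following.
\begin{itemize}
\item The blow-up $E_\sigma$ of $\sigma\cap F_0$, and the blow-ups of the points of $C\cap F_0$. These have coefficient $\frac13$.
\item If $C$ is tangent to $F_0$, let $R$ be the blow-up of the point of tangency. We then also have the blow-up $T$ of $R\cap C\cap F_0$, with coefficient $\frac23$, and the blow-ups $E_C$ of $T\cap C$ and $E_F$ of $T\cap F_0$, with coefficient $\frac13$.
\end{itemize}
For $m=4$ we get part of this list, with smaller coefficients. All listed divisors have $A_0(v)\leq2v(F_0)$, so one further blow-up has $A_0(v)\leq3v(F_0)$. By induction, $\tilde S\to\bbf_\ell$ uses only listed blow-ups. Moreover $\gamma_{F_0},\gamma_T<\frac23$, and the other curves over $F_0$ have $\gamma<\frac13$. Suppose that three curves survive.

Assume first that $T$ is absent. The fibre consists of $F_0$ and $j=-F_0^2\geq2$ disjoint $(-1)$-curves. One of them meets $C$, and positivity of $H$ on it gives $\gamma_{F_0}<\frac13$. By \eqref{adj}, $j=2$ and $F_0$ does not survive. This is a contradiction.

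Assume now that $T$ is present. The $(-2)$-curve $R$ does not survive. If $F_0$ survives, then $\gamma_{F_0}=\frac12$. If $E_\sigma$ is present, then $\sigma^2\leq-4$ and $\gamma_\sigma\geq\frac12$. Since $H\cdot E_\sigma>0$, at most one of $F_0$ and $E_\sigma$ is a surviving curve.

If $E_C$ is present, then $H\cdot E_C>0$ gives $\gamma_T<\frac13$. So $T$ is a contracted $(-2)$-curve, $E_F$ is absent, and at most two curves survive. If $E_C$ is absent, the three survivors are $T$, $E_F$ and one of $F_0,E_\sigma$. Then $\gamma_T=\frac12$. Also $\gamma_{F_0}\geq\frac12$, because either $F_0$ survives or $F_0^2=-4$. This gives $H\cdot E_F\leq0$, again a contradiction.
\end{proof}

\subsection{The classification}
Let $M$ be simply connected with a positive Sasakian structure. Suppose that the torsion of $H_2(M,\bbz)$ is not that of a manifold in (a). By \eqref{H2}, either $g=1$ and $m\geq6$, or Proposition \ref{higher} applies. In the first case $b_2(M)\leq8$ by \eqref{nine}, and $b_2(M)=0$ is impossible for $30\mid m$ by \cite[Theorem 1.6]{Kol05}. So in both cases $M$ has the homology of a manifold in (b), (c) or (d). If $M$ is not spin, then $w_2$ is the reduction of $c_1(\cald)$, and $b_2(M)\geq1$. Together with Section \ref{exsec}, this settles which manifolds occur, with or without the condition $c_1(\cald)=0$.

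For $M$ in (c) or (d), either $m\lambda_g>1$, or $(m,g)=(6,1)$ and $\rho(S)\geq3$. Proposition \ref{eps} in the first case, and Lemmas \ref{caselc} and \ref{casenlc} in the second, bound $A_\Delta$ from below. By Lemma \ref{bounded} there are finitely many components, and hence finitely many contact structures. For $M$ in (a) or (b) there are infinitely many contact structures by Section \ref{exsec}, and countably many components by Lemma \ref{bounded}. Theorems \ref{infinite} and \ref{finite} follow. \qed

\section{Sasaki-Einstein Metrics}\label{SEsec}
We shall verify the condition
\begin{equation}\label{alpha}
(S,\Delta+D)\text{ is lc for every effective $\bbq$-divisor } D\equiv H.
\end{equation}
It implies that all the pairs $(S,\Delta+\frac34D)$ are klt. As $\frac34>\frac23$, the criterion of Demailly and Koll\'ar \cite{DK} then gives a K\"ahler-Einstein orbifold metric on $\calz$. When $H=IL$, this metric lifts after rescaling to an SE structure on the circle bundle \cite[Chapter 11]{BG}.

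\subsection{The manifolds in (b), (c) and (d)}
Here $m\lambda_g\geq1$. Suppose that \eqref{alpha} fails for $D$. The coefficient of $C$ in $\Delta+D$ is at most $1$, since $K_S+C$ is effective. Choose an effective $D_0\equiv H$ containing $C$, with $(S,\Delta+D_0)$ klt. For some $0<s<1$ the boundary $\Delta+sD+(1-s)D_0$ is lc but not klt. Its coefficient along $C$ is $1-\lambda$ with $0<\lambda<1/m\leq\lambda_g$. This contradicts Lemma \ref{key}.

So every component of $\Mc(M)$ contains an SE structure. By Sections \ref{mainfam} and \ref{m6fam}, the statement of Theorem \ref{SE} about $M_6$ and $M_\infty\#M_6$ follows.

\subsection{The manifolds $kM_\infty\#nM_2$}
Let $Y=\bbf_{n-1}$, fix $\sigma$ and a fibre $F$, and let $C\in|2\sigma+2nF|$ be general. It has genus $n$ and meets each of $\sigma$ and $F$ transversally in two points. Also
$$K_Y+\tfrac12C+\sigma+F\equiv0.$$
Put $j=k-2\geq0$. Choose pairs of coprime positive integers $(c_i,q_i)$, for $0\leq i\leq j$, such that
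$$n\leq\frac{c_0}{q_0}<\frac{c_1}{q_1}<\dots<\frac{c_j}{q_j},$$
and such that $N_1=\sum c_i$ and $N_2=\sum q_i$ are odd and at least $5$. This is possible with $N_1$ arbitrarily large. For example, take $q_i=1$ for $i>0$ and $q_0\in\{5,6\}$ according to parity. Then take $c_0$ to be a large prime and the remaining $c_i$ even and increasing.

At $\sigma\cap F$ use the toric coordinates in which $\sigma$ and $F$ are the rays $(1,0)$ and $(0,1)$. Put $u_0=(N_1,0)$ and $u_{i+1}=u_i+(-c_i,q_i)$, so that $u_{j+1}=(0,N_2)$. Let $D_i$ be the toric divisor of the ray through $u_i$, and $m_i$ the divisibility of $u_i$. Thus $D_0=\sigma$ and $D_{j+1}=F$.

Write $N_1=2p-1$. Let $S\to Y$ extract $D_1,\dots,D_j$, together with the toric divisor $Z$ over one point of $\sigma\cap C$ that has $\ord_Z\sigma=p$ and $\ord_ZC=1$. Then $\rho(S)=k+1$. Put
$$\Delta=\tfrac12C+\sum_{i=0}^{j+1}\big(1-\tfrac1{m_i}\big)D_i,\qquad\text{so that}\qquad H=\tfrac12Z+\sum_{i=0}^{j+1}\frac{D_i}{m_i}.$$
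The broken line $u_0,\dots,u_{j+1}$ is strictly convex, so $H\cdot D_i>0$ for $1\leq i\leq j$. The remaining degrees are
$$H\cdot Z=\frac1{N_1}-\frac1{2p},\qquad H\cdot\sigma=\frac1{N_1}\Big(\frac{c_0}{q_0}-n+\frac12\Big),\qquad H\cdot F=\frac{q_j}{N_2c_j},$$
and they are positive. The support of $H$ is the complement of $\bbc^2$, so $H$ is ample.

Up to sign, the differences in \eqref{edge} are $(-c_i,q_i)$, $(N_1,-2)$, $(N_2,-2)$, $(N_1-p,-1)$ and $(p,-1)$. All are primitive. In the basis $Z,D_0,\dots,D_{j+1}$ of $\Cl(S)$, the coefficient of $Z$ in $C$ is $2p-1$. So $\Pic(\calz)$ is torsion free. The coefficient of $Z$ in each of its classes lies in $\frac12\bbz$, so $I=1$. Lemma \ref{realize} and \eqref{H2} give a structure on $kM_\infty\#nM_2$.

We now prove \eqref{alpha}. The pair $(S,\Delta+D)$ is crepant to its image on $Y$. That image has the boundary
$$\tfrac12C+(1-\omega_1)\sigma+(1-\omega_2)F+\Omega,\qquad\Omega\equiv\omega_1\sigma+\omega_2F.$$
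Here $\Omega\geq0$ contains neither $\sigma$ nor $F$, and $0\leq\omega_i\leq1/N_i\leq\frac15$. Since $\Omega\cdot F=\omega_1$, the restriction of $\frac12C+(1-\omega_1)\sigma+\Omega$ to $F$ has all coefficients at most $1$. By inversion of adjunction the pair is lc along $F$. Since $\Omega\cdot\sigma\leq\omega_2$, the same argument applies along $\sigma\setminus F$. At any other point the boundary has multiplicity at most $\frac12+\omega_1+\omega_2<1$. So \eqref{alpha} holds.

It remains to compare the contact structures. The affine plane contributes to $e(\calz)$ a constant depending only on $n$. At infinity, the only negative contributions are $-N_1$ and $-N_2$, from $\sigma$ and $F$ with their three special points removed. The remaining point of $C\cap\sigma$ contributes $2N_1$, and each point of $C\cap F$ contributes $2N_2$. Hence $\bar\chi\to\infty$ as $N_1\to\infty$, and Proposition \ref{mec} completes the proof of Theorem \ref{SE}. \qed

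\begin{thebibliography}{JKPW}

\bibitem[Ale]{Ale} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).

\bibitem[Bar]{Bar} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. \textbf{82} (1965).

\bibitem[Bou]{Bou} F. Bourgeois, \emph{A Morse-Bott approach to contact homology}, Ph.D. thesis, Stanford University, 2002.

\bibitem[BG]{BG} C. P. Boyer and K. Galicki, \emph{Sasakian Geometry}, Oxford University Press, 2008.

\bibitem[BMvK]{BMvK} C. P. Boyer, L. Macarini and O. van Koert, \emph{Brieskorn manifolds, positive Sasakian geometry, and contact topology}, Forum Math. \textbf{28} (2016).

\bibitem[BN]{BN} C. P. Boyer and M. Nakamaye, \emph{On Sasaki-Einstein manifolds in dimension five}, Geom. Dedicata \textbf{144} (2010); arXiv:0903.0152.

\bibitem[CS]{CS} T. Collins and G. Sz\'ekelyhidi, \emph{Sasaki-Einstein metrics and K-stability}, Geom. Topol. \textbf{23} (2019).

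\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem[Hep]{Hep} R. Hepworth, \emph{Morse inequalities for orbifold cohomology}, Algebr. Geom. Topol. \textbf{9} (2009).

\bibitem[JKPW]{JKPW} D. Jeong, I.-K. Kim, J. Park and J. Won, \emph{New Sasaki-Einstein $5$-manifolds}, arXiv:2203.00932.

\bibitem[Kol05]{Kol05} J. Koll\'ar, \emph{Einstein metrics on five-dimensional Seifert bundles}, J. Geom. Anal. \textbf{15} (2005), 445--476.

\bibitem[Kol09]{Kol09} J. Koll\'ar, \emph{Positive Sasakian structures on $5$-manifolds}, in Riemannian Topology and Geometric Structures on Manifolds, Birkh\"auser, 2009; arXiv:math/0612524.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

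\bibitem[KvK]{KvK} M. Kwon and O. van Koert, \emph{Brieskorn manifolds in contact topology}, Bull. Lond. Math. Soc. \textbf{48} (2016).

\bibitem[LST]{LST} Y. Liu, T. Sano and L. Tasin, \emph{Infinitely many families of Sasaki-Einstein metrics on spheres}, J. Differential Geom. \textbf{130} (2025).

\bibitem[MZ]{MZ} A. Moreno and Z. Zhou, \emph{RSFT functors for strong cobordisms and applications}, arXiv:2308.00370.

\bibitem[NP]{NP} K. Niederkr\"uger and F. Pasquotto, \emph{Resolution of symplectic cyclic orbifold singularities}, J. Symplectic Geom. \textbf{7} (2009).

\bibitem[Nor]{Nor} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem[Par]{Par} J. Pardon, \emph{Contact homology and virtual fundamental cycles}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[PW]{PW} J. Park and J. Won, \emph{Simply connected Sasaki-Einstein rational homology $5$-spheres}, Duke Math. J. \textbf{170} (2021).

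\bibitem[Sho]{Sho} V. V. Shokurov, \emph{Complements on surfaces}, J. Math. Sci. \textbf{102} (2000).

\bibitem[Sma]{Sma} S. Smale, \emph{On the structure of $5$-manifolds}, Ann. of Math. \textbf{75} (1962).

\bibitem[Ust]{Ust} I. Ustilovsky, \emph{Infinitely many contact structures on $S^{4m+1}$}, Internat. Math. Res. Notices (1999).

\end{thebibliography}
\end{document}
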